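# The PI-exponent exists for all finite-dimensional algebras and for Lie algebras with cocharacter in a hook

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the PI-exponent $\lim c_n(A)^{1/n}$ exists for every finite-dimensional nonassociative algebra $A$ over any field. In characteristic zero we prove the same for every Lie algebra whose cocharacter lies in a hook. This class contains all almost nilpotent Lie algebras, all Lie algebras satisfying a Capelli identity, and all special Lie algebras. In characteristic zero the exponent $\beta$ is in both cases an algebraic number, and $c_n$ equals $\beta^n$ up to polynomial factors.

## 1. Introduction

Let $A$ be an algebra, not necessarily associative, over a field $F$. Let $P_n(A)$ be the space of maps $A^n\to A$ spanned by the multilinear monomials of degree $n$. Equivalently, it is the space of multilinear polynomials modulo the identities of $A$. The *codimensions* of $A$ are $c_n(A)=\dim P_n(A)$. A central problem in the quantitative theory of identities is whether the *PI-exponent*
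$$\exp(A)=\lim_{n\to\infty}c_n(A)^{1/n}$$
exists.

### Previous results

In characteristic zero the exponent is known to exist and to be an integer for the following classes:

- associative PI-algebras, as conjectured by Amitsur (Giambruno–Zaicev [5]);
- finite-dimensional Lie algebras (Zaicev [17]);
- finite-dimensional Jordan and alternative algebras (Giambruno–Shestakov–Zaicev [4]);
- Lie algebras with nilpotent commutator subalgebra (Mishchenko–Petrogradsky [11]);
- finitely generated associative PI-algebras regarded as Lie algebras (Giambruno–Zaicev [6]).

In general every real number greater than $1$ is an exponent [3], and the limit can fail to exist even when $c_n$ is exponentially bounded (Zaicev [18]). Two basic cases have remained open.

*Finite-dimensional algebras.* Existence is known for simple algebras (Giambruno–Zaicev [7]). There are analogous results for the graded exponent of simple Lie superalgebras (Repovš–Zaicev [15]) and for algebras that are simple under a generalized Hopf action (Gordienko [8]). The general problem is recorded in [15] and [16]. In [21] it is raised even for solvable Lie superalgebras.

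*Infinite-dimensional Lie algebras.* A Lie algebra is *almost nilpotent* if it has a nilpotent ideal of finite codimension. It is *special* if it embeds in an associative PI-algebra. Repovš and Zaicev [14] proved existence and integrality for two kinds of almost nilpotent algebras: the nilpotent-by-semisimple ones and the soluble special ones. Integrality fails for general almost nilpotent Lie algebras (Zaicev–Mishchenko [19]), and their methods leave existence open.

### New results

In the finite-dimensional case we allow an arbitrary set $H$ of linear operators on $A$ as extra unary operations. Monomials are then built from variables by multiplication and by applying elements of $H$. The case $H=\emptyset$ gives the ordinary codimensions. Other choices give the graded, involution, differential and Hopf codimensions. We call $A$ *nilpotent* if $c_n(A)=0$ for some $n$.

**Theorem A.** *Let $A$ be a finite-dimensional algebra over an arbitrary field $F$, with an arbitrary set of operators $H$. Then $\beta=\exp(A)$ exists. If $\operatorname{char}F=0$ and $A$ is not nilpotent, then $\beta$ is an algebraic number, and there is a constant $C$ such that*
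$$C^{-1}n^{-C}\beta^n\le c_n(A)\le Cn^C\beta^n\qquad(n\ge1).\tag{1}$$

A formula for $\beta$ is given in (4) below.

In characteristic zero, the cocharacter of a Lie algebra $L$ *lies in a hook* if there is $d\geq 1$ such that $\lambda_{d+1}\le d$ whenever the irreducible character $\chi_\lambda$ of the symmetric group $\mathfrak S_n$ occurs in $P_n(L)$.

**Theorem B.** *Let $L$ be a non-nilpotent Lie algebra over a field of characteristic zero whose cocharacter lies in a hook. Then $\beta=\exp(L)$ exists and is an algebraic number, and $c_n(L)$ satisfies (1).*

**Corollary C.** *In characteristic zero the PI-exponent exists and is algebraic for every Lie algebra satisfying a Capelli identity, every almost nilpotent Lie algebra, and every special Lie algebra.*

*Proof.* A Capelli identity bounds the number of rows of $\lambda$. Almost nilpotent Lie algebras satisfy a Capelli identity [14, Lemma 1]. If $L$ embeds in an associative PI-algebra $R$, then $P_n(L)$ is a subquotient of $P_n(R)$, and the cocharacter of $R$ lies in a hook by the Amitsur–Regev theorem [1]. Nilpotent algebras have exponent $0$. ∎

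"Algebraic" cannot be replaced by "integer" in either theorem [19, 20]. So these results are the form of Amitsur's conjecture that survives in the two classes.

The proofs are independent apart from Section 2. Both compare $c_n$ with the growth of a commutative algebra, or of a module over one. Absorbing traces into alternating sets of variables is an idea of Razmyslov [13] and Zubrilin [22]. The passage to superalgebras and the use of sparse identities follow Kemer (see [10]). Our admissible sets are modelled on those of [5].

## 2. Preliminaries

Codimensions and cocharacters are unchanged by extension of scalars, so we assume that $F$ is algebraically closed. We write $a_n\preccurlyeq b_n$ if $a_n\le Cn^Cb_n$ for some $C$ and all large $n$.

**Lemma 2.1.** *For every fixed $j\ge0$ we have $c_{n+j}\preccurlyeq c_n$.*

*Proof.* A multilinear monomial of degree $n+1\geq 2$ has a submonomial involving exactly two variables. It is therefore obtained by substituting a monomial of degree $2$ into one of degree $n$. Hence $c_{n+1}\le\binom{n+1}2c_2c_n$. ∎

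For $v\in\mathbb R_{\ge0}^r$ put
$$|v|=\sum v_i,\qquad \Phi(v)=\frac{|v|^{|v|}}{\prod v_i^{v_i}}\qquad(0^0=1).$$
Then $\Phi(tv)=\Phi(v)^t$. Moving $v$ a bounded distance changes $\Phi(v)$ by at most a polynomial factor in $|v|$.

Let $\lambda\vdash n$ satisfy $\lambda_{d+1}\le d$, and let $\lambda'$ be the conjugate partition. The hook formula and Stirling's formula give the standard estimate (cf. [2, 7])
$$\chi_\lambda(1)=\Phi(\hat\lambda)\,n^{O(1)},\qquad \hat\lambda=(\lambda_1,\dots,\lambda_d,\lambda'_1,\dots,\lambda'_d).\tag{2}$$
The implied constant depends only on $d$, and $n\le|\hat\lambda|\le n+d^2$. If $\lambda$ has at most $d$ rows, we may replace $\hat\lambda$ by $\lambda$.

In the rest of this section $\operatorname{char}F=0$ and $G$ is a finite product of general linear groups. A polynomial $G$-module $N=\bigoplus N_n$ is graded by degree. Let $\|N\|_n$ be the maximum of $\Phi$ on the highest weights of $N_n$, with $\|N\|_n=0$ if $N_n=0$.

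We say that $N$ has *finite type* if it is isomorphic, as a $G$-module, to a finitely generated $G$-equivariant module over a finitely generated commutative $G$-algebra $R$. Here $R$ is required to be a polynomial $G$-module with $R_0=F$. In this case $\dim N_n$ is polynomially bounded.

**Proposition 2.2.** *Let $N$ be infinite-dimensional and of finite type. There are an algebraic number $\beta\ge1$ and a constant $k$ such that*
$$\|N\|_n\preccurlyeq\beta^n\preccurlyeq\max_{0\le j\le k}\|N\|_{n+j}.$$

*Proof.* Let $U$ be a maximal unipotent subgroup of $G$. By the Hadžiev–Grosshans theorem [9], the $U$-invariants of a finitely generated commutative rational $G$-algebra form a finitely generated algebra. Apply this to $R\oplus N$, with $N^2=0$. It shows that $R^U$ is finitely generated and that $N^U$ is a finitely generated $R^U$-module.

Both are graded by weights. So $N^U$ has a finite filtration whose factors are shifts of graded domains $R^U/\mathfrak p$. The weights of such a domain form a finitely generated monoid. Thus the highest weights of $N$ form a finite union of sets
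$$\nu+\mathbb Ns_1+\dots+\mathbb Ns_l,\qquad \nu,s_i\in\mathbb N^r,\quad s_i\ne0.\tag{3}$$
It suffices to treat one such set with $l\ge1$, and then take the largest of the resulting numbers $\beta$.

Let $\Pi$ be the convex hull of the points $s_i/|s_i|$, and let $\beta=\Phi(p)$ be the maximum of $\Phi$ on $\Pi$. Then $\Phi(s)\le\beta^{|s|}$ for all $s\in\sum\mathbb Ns_i$, which gives the upper bound. Write $p=\sum a_is_i$ with $a_i\ge0$. The weight $\nu+\sum\lceil na_i\rceil s_i$ has degree at least $n$ and lies at bounded distance from $np$. This gives the lower bound.

It remains to show that $\beta$ is algebraic. The point $p$ lies in the relative interior of a face of $\Pi$. Coordinates that vanish at $p$ vanish on this face, and we delete them. The affine span $\Lambda$ of the face is defined over $\mathbb Q$, and its direction vectors have coordinate sum $0$. Since $p$ is a critical point of $-\sum p_i\log p_i$ on $\Lambda$, we have
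$$\prod_i p_i^{v_i}=1$$
for each $v$ in an integral basis of the direction space of $\Lambda$.

By strict concavity, $p$ is the only positive solution of these equations in $\Lambda$. A one-point semialgebraic set defined over $\mathbb Q$ has algebraic coordinates, so the $p_i$ are algebraic. Finally, choose a rational point $q\in\Lambda$. Then $\sum(p_i-q_i)\log p_i=0$, so $\beta=\prod p_i^{-q_i}$ is algebraic. ∎

## 3. Finite-dimensional algebras

### 3.1. A formula for the exponent

Let $A\neq0$ be finite-dimensional. The characteristic is arbitrary until §3.4. Replacing $H$ by a subset with the same span, we may assume that $H$ is finite.

Let $M\subseteq\operatorname{End}A$ be the unital algebra generated by $H$ and by all left and right multiplications $L_a,R_a$. The $M$-submodules of $A$ are the $H$-invariant ideals. Every element of $M$ is a linear combination of products of at most $\dim M$ of these generators.

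Let $J$ be the radical of $M$, and let $V_\alpha$ $(\alpha\in\Omega)$ be the simple $M$-modules. Then $M/J=\prod_\alpha\operatorname{End}V_\alpha$. Lift the identity elements of the factors to orthogonal idempotents $\varepsilon_\alpha\in M$ with sum $1$.

A *marked monomial* is an expression built from elements of $A$ by multiplying and by applying elements of $M$. Call $S\subseteq\Omega$ *admissible* if some marked monomial with nonzero value contains an application of $\varepsilon_\alpha$ for every $\alpha\in S$. Subsets of admissible sets are admissible.

A *context* is a product, possibly empty, of operators $h\in H$, $L_w$ and $R_w$, where the $w$ are monomials in variables $x_1,x_2,\dots$. When the variables take values in $A$, a context takes values in $M$.

For $S\subseteq\Omega$, let $T_S(n)\subseteq(A^{\otimes n})^*$ be the span of the forms
$$\operatorname{tr}_{V_{\alpha_1}}(u_1)\cdots\operatorname{tr}_{V_{\alpha_r}}(u_r),\qquad \alpha_i\in S,$$
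where the contexts $u_1,\dots,u_r$ together contain each of $x_1,\dots,x_n$ exactly once. Put $T_S(0)=F$ and
$$t_S(n)=\dim T_S(n),\qquad \beta_S=\sup_{n\ge1}t_S(n)^{1/n}\le\dim A.$$
Since $T_S(n)\otimes T_S(m)\subseteq T_S(n+m)$, we have $t_S(n+m)\ge t_S(n)t_S(m)$. We shall prove
$$\exp(A)=\max\{\beta_S: S\text{ admissible}\}.\tag{4}$$

### 3.2. The lower bound

**Lemma 3.1.** *If $S$ is admissible, then $t_S(n)\preccurlyeq c_n(A)$.*

*Proof.* We may assume $S\ne\emptyset$. Put $B_\alpha=\varepsilon_\alpha M\varepsilon_\alpha$ and $J_\alpha=\varepsilon_\alpha J\varepsilon_\alpha$, so that $B_\alpha/J_\alpha=\operatorname{End}V_\alpha$. Take a marked monomial witnessing admissibility. For each $\alpha\in S$, replace one occurrence of $\varepsilon_\alpha$ by a variable element of $B_\alpha$. This gives a nonzero multilinear map
$$\Psi:\prod_{\alpha\in S}B_\alpha\to A.$$

Choose integers $n_\alpha\ge0$, with maximal sum, such that $\Psi$ is nonzero on $\prod J_\alpha^{n_\alpha}$, where $J_\alpha^0=B_\alpha$. Choose $b_\alpha\in J_\alpha^{n_\alpha}$ and $\varphi\in A^*$ with $\varphi\Psi((b_\alpha))\ne0$. The multilinear form
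$$\psi((z_\alpha))=\varphi\Psi((z_\alpha b_\alpha))$$
is nonzero. By maximality it vanishes whenever some $z_\alpha$ lies in $J_\alpha$. It is therefore a form on $\prod\operatorname{End}V_\alpha$. Fix rank-one operators $p_\alpha\in\operatorname{End}V_\alpha$ with $\psi((p_\alpha))=1$.

Next we rewrite an arbitrarily long product of traces on $V_\alpha$ using a bounded number of matrix entries. Let $v_1,\dots,v_k$ be a basis of $V_\alpha$, and put
$$\omega=\sum_{\pi\in\mathfrak S_k}\operatorname{sgn}(\pi)\,v_{\pi(1)}\otimes\dots\otimes v_{\pi(k)}.$$
Let $\Delta(u)$ be the sum of the actions of $u$ on the $k$ tensor factors. In every characteristic $\Delta(u)\omega=\operatorname{tr}(u)\omega$. Hence
$$\prod_{j=1}^r\operatorname{tr}_{V_\alpha}(u_j)=\bigl\langle v_1^*\otimes\dots\otimes v_k^*,\ \Delta(u_1)\cdots\Delta(u_r)\omega\bigr\rangle.$$
The right side is a linear combination of products
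$$\theta_\alpha=\prod_{i=1}^kv_i^*(u'_iv_{\pi(i)}),$$
where the variables are distributed among contexts $u'_1,\dots,u'_k$. So $T_S(n)$ is contained in the span of the multilinear forms $\prod_{\alpha\in S}\theta_\alpha$.

Given $\theta_\alpha$, choose $q_0,\dots,q_k\in M$ acting on $V_\alpha$ as suitable rank-one operators, so that
$$z_\alpha=\varepsilon_\alpha q_0u'_1q_1\cdots u'_kq_k\varepsilon_\alpha$$
acts on $V_\alpha$ as $\theta_\alpha p_\alpha$. Then $\prod\theta_\alpha=\psi((z_\alpha))$.

Outside the contexts $u_i'$, this expression contains a number of constants from $A$ and from $M$ that is bounded independently of $n$. Expand the constants from $M$ in the generators. We find that $T_S(n)$ lies in the span of the forms
$$\varphi\bigl(w(x_1,\dots,x_n,a_1,\dots,a_j)\bigr),\qquad j\le\kappa.$$
Here $\kappa$ is independent of $n$, $w$ is a multilinear monomial, and the $a_i$ belong to a fixed basis of $A$. Therefore
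$$t_S(n)\le\sum_{j\le\kappa}(\dim A)^jc_{n+j}(A),$$
and Lemma 2.1 finishes the proof. ∎

### 3.3. The upper bound

We first bound the codimensions using all traces.

**Lemma 3.2.** *There is $k$ such that $c_n(A)\preccurlyeq\max_{|l-n|\le k}t_\Omega(l)$.*

*Proof.* Let $Z_k$ be the span of all multilinear forms
$$\theta\bigl((x_i)_{i\in I},a_1,\dots,a_j\bigr)\prod_{i\in I'}\varphi_i(x_i),$$
where $\theta\in T_\Omega(|I|+j)$, $a_i\in A$, $\varphi_i\in A^*$ and $j+|I'|\le k$. A product of forms from $Z_k$ and $Z_{k'}$ in disjoint variables lies in $Z_{k+k'}$.

The $a_i$ and $\varphi_i$ may be taken from fixed bases. So the forms in $Z_k$ with variables $x_1,\dots,x_n$ span a space of dimension $\preccurlyeq\max_{|l-n|\le k}t_\Omega(l)$. It suffices to find $k$ such that $\varphi(w)\in Z_k$ for all $\varphi\in A^*$ and all multilinear monomials $w$.

Put $\mu=\dim M$. Every linear functional on $\operatorname{End}V_\alpha$ has the form $\operatorname{tr}_{V_\alpha}(q\,\cdot)$ with $q\in M$. Hence the matrix entries on $V_\alpha$ of a multilinear context lie in $Z_\mu$. Likewise, those of $L_{mw}$ and $R_{mw}$ lie in $Z_{2\mu}$ for every $m\in M$.

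Define the $M$-submodule
$$D_\alpha=\{a\in A:\ L_{ma}\text{ and }R_{ma}\text{ annihilate }V_\alpha\text{ for all }m\in M\}.\tag{5}$$
The functionals vanishing on $D_\alpha$ are spanned by the matrix entries of $a\mapsto L_{ma}$ and $a\mapsto R_{ma}$ on $V_\alpha$. Thus $\varphi(w)\in Z_{2\mu}$ whenever $\varphi(D_\alpha)=0$.

Fix a composition series $0=A_0\subset\dots\subset A_r=A$ of $M$-modules. We prove by descending induction on $i$ that some $k$ works for all $\varphi$ vanishing on $A_i$. This is trivial for $i=r$. Assume it for $i$, let $\varphi(A_{i-1})=0$, and let $A_i/A_{i-1}\cong V_\alpha$.

*Case 1: $A_iA_i\not\subseteq A_{i-1}$.* Then $D_\alpha$ contains $A_{i-1}$ but not $A_i$, so $D_\alpha\cap A_i=A_{i-1}$. Hence $\varphi$ is the sum of a functional vanishing on $A_i$ and one vanishing on $D_\alpha$. Both have been dealt with.

*Case 2: $A_iA_i\subseteq A_{i-1}$.* Extend the quotient map $A_i\to V_\alpha$ to a linear map $\pi:A\to V_\alpha$. Define $\rho$ and $\rho_h$ by
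$$\pi(ab)=L_a\pi(b)+R_b\pi(a)+\rho(a,b),\qquad \pi(ha)=h\pi(a)+\rho_h(a).$$
The map $\rho_h$ vanishes on $A_i$. By the hypothesis of this case, $\rho$ vanishes if either argument lies in $A_i$.

Applying these formulas recursively expresses $\pi(w)$ as a sum of terms
$$u\,\pi(x_j),\qquad u\,\rho(w',w''),\qquad u\,\rho_h(w'),$$
where $u$ is a context and $w',w''$ are submonomials of $w$. Each coordinate of such a term is a sum of products of one matrix entry of $u$ and at most two further factors. Each further factor is a linear form in one variable or is covered by the induction hypothesis. So the coordinates of $\pi(w)$ lie in some $Z_{k'}$ with $k'$ independent of $w$.

Finally, $\varphi$ is a linear combination of coordinates of $\pi$ and a functional vanishing on $A_i$. ∎

Call $S\subseteq\Omega$ *closed* if $\varepsilon_\gamma A\subseteq D_\alpha$ for all $\alpha\in S$ and $\gamma\notin S$. An intersection of closed sets is closed.

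**Lemma 3.3.** *Every maximal admissible set is closed.*

*Proof.* Let $S$ be admissible, let $\alpha\in S$, and suppose that $\varepsilon_\gamma a\notin D_\alpha$. For some $m\in M$, left or right multiplication by $m\varepsilon_\gamma a$ is an operator $O$ that is nonzero on $V_\alpha$. Thus $\varepsilon_\alpha\in MOM+J$. Since $\varepsilon_\alpha$ is idempotent and $J$ is nilpotent, $\varepsilon_\alpha\in MOM$.

Write $\varepsilon_\alpha=\sum_i\varepsilon_\alpha p_iOq_i$ with $p_i,q_i\in M$. Substitute this for one occurrence of $\varepsilon_\alpha$ in a marked monomial witnessing the admissibility of $S$. Some summand is nonzero, and it witnesses the admissibility of $S\cup\{\gamma\}$. If $S$ is maximal, then $\gamma\in S$. ∎

Put $\varepsilon_S=\sum_{\alpha\in S}\varepsilon_\alpha$. Let $A_S$ be the space $\varepsilon_SA$ with product $\varepsilon_S(ab)$ and operators $\varepsilon_Sh$ for $h\in H$.

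**Lemma 3.4.** *If $S$ is closed, then $c_n(A_S)\preccurlyeq\beta_S^n$.*

*Proof.* We may assume $S\neq\emptyset$. The $H$-invariant ideal $D=\bigcap_{\alpha\in S}D_\alpha$ contains $(1-\varepsilon_S)A$. So $a$ and $\varepsilon_Sa$ have the same left and right actions on $V_\alpha$ for $\alpha\in S$. It follows that the chain $\varepsilon_SA_i$, with repetitions removed, is a composition series of $A_S$. Its factors are modules $V_\alpha$ with $\alpha\in S$, with their original actions.

By induction on monomials, the values of a monomial computed in $A_S$ and in $A$ are congruent modulo $D$. Hence the trace forms of $A_S$ in degree $l$ are restrictions of forms in $T_S(l)$. They span a space of dimension at most $\beta_S^l$. Now apply Lemma 3.2 to $A_S$. ∎

*Proof of (4).* Let $\beta$ be the right side of (4), and let $S_1,\dots,S_r$ be the maximal admissible sets. For nonempty $I\subseteq\{1,\dots,r\}$, the set $S_I=\bigcap_{i\in I}S_i$ is admissible and closed.

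Let $w$ be a multilinear monomial. Insert $1=\sum\varepsilon_\alpha$ in front of every submonomial, including the variables and $w$ itself, and expand. The terms are indexed by labellings of the submonomials by elements of $\Omega$. A term vanishes unless its set of labels lies in some $S_i$.

The sum of the terms with all labels in $S$ is $w_{A_S}(\varepsilon_Sx_1,\dots,\varepsilon_Sx_n)$, where $w_{A_S}$ denotes $w$ computed in $A_S$. Inclusion–exclusion gives
$$w(x_1,\dots,x_n)=\sum_{I\ne\emptyset}(-1)^{|I|-1}\,w_{A_{S_I}}(\varepsilon_{S_I}x_1,\dots,\varepsilon_{S_I}x_n).$$
By Lemma 3.4,
$$c_n(A)\le\sum_Ic_n(A_{S_I})\preccurlyeq\beta^n.\tag{6}$$

Conversely, fix an admissible $S$ and $m\ge1$, and put $k=\lceil n/m\rceil$. Lemmas 3.1 and 2.1 give
$$t_S(m)^k\le t_S(km)\preccurlyeq c_{km}(A)\preccurlyeq c_n(A).$$
So $\liminf c_n(A)^{1/n}\ge t_S(m)^{1/m}$. Taking the supremum over $m$ and $S$ proves (4). ∎

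### 3.4. Characteristic zero

Assume that $\operatorname{char}F=0$ and that $A$ is not nilpotent. Then $\beta=\beta_S\ge1$ for some maximal admissible set $S$.

Put $d=\dim A$. Let $\mathcal T$ be the algebra of polynomial functions on $A^d$ generated by all $\operatorname{tr}_{V_\alpha}(u)$, where $\alpha\in S$ and $u$ is a context in $x_1,\dots,x_d$, not necessarily multilinear. The group $GL_d$ acts on $\mathcal T$ by linear substitutions of the variables.

**Lemma 3.5.** *The algebra $\mathcal T$ is finitely generated.*

*Proof.* Put $\bar A=A/\bigcap_{\alpha\in S}D_\alpha$. It acts on both sides of each $V_\alpha$ with $\alpha\in S$. Since $S$ is closed, every composition factor of $\bar A$ is one of these $V_\alpha$.

Consider the vector space of all collections of the following tensors:

- a map $\bar A\otimes\bar A\to\bar A$;
- two maps $\bar A\otimes V_\alpha\to V_\alpha$ for each $\alpha\in S$;
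- for each $h\in H$, an endomorphism of $\bar A$ and one of each $V_\alpha$;
- vectors $x_1,\dots,x_d\in\bar A$.

The group $GL(\bar A)\times\prod_{\alpha\in S}GL(V_\alpha)$ acts on this space. By Hilbert's theorem its invariant ring is finitely generated. By the first fundamental theorem of invariant theory, this ring is spanned by complete contractions of the tensors (cf. [12]).

Each tensor has exactly one output. So every connected component of a contraction diagram is one oriented cycle with trees attached. The leaves are vectors of $\bar A$, so the trees are monomials in the $x_i$. The cycle lies entirely in $\bar A$ or entirely in one $V_\alpha$. Thus the invariant ring is generated by the traces of contexts on $\bar A$ and on the $V_\alpha$.

Specialize all tensors except the $x_i$ to the actual structure maps. A trace on $\bar A$ becomes a sum of traces on its composition factors. The image of the invariant ring is therefore exactly $\mathcal T$. ∎

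We have $\mathcal T_n\cong T_S(n)\otimes_{\mathfrak S_n}(F^d)^{\otimes n}$. All partitions occurring in $T_S(n)\subseteq(A^*)^{\otimes n}$ have at most $d$ rows. By Schur–Weyl duality they are exactly the highest weights of $\mathcal T_n$, with the same multiplicities. The sum of these multiplicities is at most $\dim\mathcal T_n$, which is polynomially bounded. By (2), $t_S(n)$ and $\|\mathcal T\|_n$ agree up to polynomial factors.

Proposition 2.2 now gives an algebraic number $\gamma$ with
$$t_S(n)\preccurlyeq\gamma^n\preccurlyeq\max_{0\le j\le k}t_S(n+j).$$
Supermultiplicativity of $t_S$ forces $\gamma=\beta_S$. Lemmas 3.1 and 2.1 then give $\beta^n\preccurlyeq c_n(A)$. Together with (6), this completes the proof of Theorem A. ∎

## 4. Lie algebras

Let $L$ and $d$ be as in Theorem B. We encode the cocharacter of $L$ in a finitely generated Lie superalgebra $\mathfrak q$. We then bound $\mathfrak q$ by finitely many modules of finite type, none of which grows faster than $c_n(L)$.

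### 4.1. The superalgebra

Let $V=V_0\oplus V_1$ be a superspace with $\dim V_0=\dim V_1=d$ and homogeneous basis $X$. Put $G=GL(V_0)\times GL(V_1)$, and let $\mathfrak S_n$ act on $V^{\otimes n}$ with the Koszul signs. Let $\mathfrak f$ be the free Lie superalgebra on $X$. Its quotient
$$\mathfrak q=\bigoplus_{n\ge1}P_n(L)\otimes_{\mathfrak S_n}V^{\otimes n}$$
satisfies every multilinear identity of $L$, with Koszul signs. The group $G$ acts on $\mathfrak q$ by automorphisms.

Let $[\lambda]$ be the irreducible $\mathfrak S_n$-module of a partition with $\lambda_{d+1}\le d$. By [2], the $G$-module $[\lambda]\otimes_{\mathfrak S_n}V^{\otimes n}$ is nonzero. Its highest weights are the pairs $(\mu,\nu)$ of partitions with at most $d$ parts such that $\chi_\mu\otimes\chi_{\nu'}$ occurs in the restriction of $\chi_\lambda$ to $\mathfrak S_{|\mu|}\times\mathfrak S_{|\nu|}$.

Such a pair satisfies $\mu\subseteq\lambda$, $\nu\subseteq\lambda'$ and $|\mu|+|\nu|=n$. It is therefore within distance $d^2$ of $\hat\lambda$. By (2),
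$$\Phi(\mu,\nu)=\chi_\lambda(1)\,n^{O(1)}.\tag{7}$$
The number of irreducible summands of $P_n(L)$ is at most $\dim\mathfrak q_n$. Hence
$$c_n(L)\preccurlyeq\dim\mathfrak q_n\cdot\|\mathfrak q\|_n.\tag{8}$$

We now adjoin countably many variables $y$, called *slots*. A slot is a sum $y=y^0+y^1$ of a new even generator and a new odd generator. Let $\mathfrak F$ be the free Lie superalgebra on $X$ and all these generators.

A *substitution* is a parity-preserving endomorphism of $\mathfrak F$ that fixes $X$. It is specified by assigning to each slot an arbitrary element of $\mathfrak F$, not necessarily homogeneous. A subspace is *stable* if it is invariant under $G$ and under all substitutions. The elements that vanish under every evaluation of the slots in $\mathfrak q$ form a stable subspace $K$.

For a finite set $Y$ of slots, let $W(Y)\subseteq\mathfrak F$ be the span of the monomials having total degree one in $y^0,y^1$ for each $y\in Y$, and involving no other slots. We grade $W(Y)$ by degree in $X$. Its elements are multilinear functions of the slots in $Y$.

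The degree $n$ part of $W(Y)/(W(Y)\cap K)$ is a quotient of a sum of $2^{|Y|}$ copies of $P_{n+|Y|}(L)\otimes_{\mathfrak S_n}V^{\otimes n}$. The branching rule, (7) and Lemma 2.1 therefore give
$$\|N\|_n\preccurlyeq c_n(L)\quad\text{for every $G$-subquotient $N$ of }W(Y)/(W(Y)\cap K).\tag{9}$$

The free associative algebra $\mathcal A=F\langle X\rangle=U(\mathfrak f)$ acts on $\mathfrak F$ through the adjoint representation, written $u\cdot w$. Let $\mathcal A_+$ be its augmentation ideal. The space $\mathfrak f$ is spanned by the right-normed monomials $u\cdot x$, with $u$ a word and $x\in X$.

**Lemma 4.1.** *There is $c$ such that, for every $Y$, each $f\in W(Y)$ that is alternating in $c$ slots lies in $K$.*

*Proof.* This is Kemer's sparse identity argument. Put $r=(d+1)^2$. Let $\sum a_\pi\pi\in F\mathfrak S_r$ be the central idempotent of the square partition with $d+1$ rows. Its coefficient $a_1$ is nonzero.

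By the hook condition and the branching rule, this idempotent annihilates $P_n(L)$ when it acts on any $r$ variables. So in $\mathfrak q$ we have
$$\sum_\pi a_\pi\operatorname{sgn}(\pi)^\epsilon\, g(v_{\pi(1)},\dots,v_{\pi(r)},\dots)=0\tag{10}$$
for every multilinear Lie monomial $g$ with homogeneous arguments, provided $v_1,\dots,v_r$ all have parity $\epsilon$.

Fix values for the other slots of $f$, and consider $f(w_1,\dots,w_c)$ for right-normed monomials $w_i$. Suppose that $2r$ of the $w_i$ have length at least $2r$. Taking these in order, write the $j$-th as $u_j\cdot v_j$, where $v_j$ has length $j$. Some $r$ of the $v_j$ have the same parity.

Permuting those $v_j$ preserves the parity of every $w_i$, so (10) applies to $f$. It expresses $f(w_1,\dots,w_c)$ through values whose vectors of lengths have the same sum and are lexicographically larger.

This process terminates. So it suffices to consider values in which fewer than $2r$ of the $w_i$ have length at least $2r$. There are only finitely many shorter monomials. For large $c$, two of the $w_i$ coincide and the value is zero. ∎

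We also need a known consequence of the Nagata–Higman theorem, which says that in characteristic zero a nil algebra of bounded index is nilpotent (see [10]).

**Lemma 4.2.** *For each $m\ge1$, the span of $\{u^m:u\in\mathcal A_+\}$ contains all sufficiently long words.*

*Proof.* Call this span $D$, and let $u,w\in\mathcal A_+$. By linearization, $D$ contains
$$s_m(u,w)=\sum_{i=0}^{m-1}u^iwu^{m-1-i}.$$
So it contains $u^{m+1}=s_m(u,u^2)/m$, and hence $s_{m+1}(u,w)$. Now
$$wu^m=s_{m+1}(u,w)-s_m(u,uw),\qquad u^mw=s_{m+1}(u,w)-s_m(u,wu).$$
Thus $D$ is an ideal, and $\mathcal A_+/D$ is nilpotent by the Nagata–Higman theorem. ∎

Fix $c\ge2$ as in Lemma 4.1. Fix $\ell$ such that Lemma 4.2 holds for all $m\le c$ and all words of length at least $\ell$. Put
$$E=\mathfrak f_1\oplus\dots\oplus\mathfrak f_\ell,$$
where the subscripts denote degrees. This is a finite-dimensional $G$-module.

### 4.2. Alternating polynomials

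For $u\in\mathcal A$ and $y\in Y$, let $u_y$ be the operator on $W(Y)$ given by the substitution $y\mapsto u\cdot y$. It is linear in $u$, and $(uv)_y=v_yu_y$. Operators at different slots commute. All of them preserve the intersection of $W(Y)$ with any stable subspace.

A *type* $t$ is a nonempty finite list of integers between $1$ and $c$. Choose disjoint sets of slots of these sizes, called *blocks*, and let $Y_t$ be their union. Let $\Sigma$ be the product of the symmetric groups of the blocks, and let $e\in F\Sigma$ be the idempotent that alternates in every block.

Let $I_t$ be the span of all substitution instances of elements of $eW(Y)$, over all finite $Y\supseteq Y_t$. It is stable and does not depend on the names of the slots.

**Lemma 4.3.** *The space $I_t\cap\mathfrak f$ is the image of the evaluation map $eW(Y_t)\otimes E^{\otimes Y_t}\to\mathfrak f$.*

*Proof.* Apply the substitution that sends all slots to zero. It shows that $I_t\cap\mathfrak f$ is spanned by values $f((w_y))$ with $f\in eW(Y_t)$ and $w_y\in\mathfrak f$. We may take $f$ and the $w_y$ homogeneous in degree.

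Let $y$ belong to a block $B$ of size $m$. For $u\in\mathcal A_+$, let $\sigma_j$ be the $j$-th elementary symmetric polynomial in the commuting operators $u_b$, $b\in B$. It preserves $eW(Y_t)$. Since $\prod_{b\in B}(u_y-u_b)=0$, we have
$$f(\dots,u^m\cdot w,\dots)=\sum_{j=1}^m(-1)^{j-1}(\sigma_jf)(\dots,u^{m-j}\cdot w,\dots),$$
where the displayed argument occupies the slot $y$. All components of $\sigma_jf$ have degree greater than $\deg f$.

If $\deg w_y>\ell$, then Lemma 4.2 makes $w_y$ a linear combination of elements $u^m\cdot w$. So $f((w_y))$ is a linear combination of values $f'((w'_y))$ of the same total degree, with $f'\in eW(Y_t)$ and $\deg f'>\deg f$. This can be repeated only finitely often. At the end all arguments lie in $E$. ∎

The next proposition is the main step.

**Proposition 4.4.** *Suppose that $t$ has two entries equal to $m<c$. Let $t'$ be obtained by replacing them with the single entry $m+1$. Then the $G$-module*
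$$N=eW(Y_t)\big/\bigl(eW(Y_t)\cap(K+I_{t'})\bigr)$$
*has finite type.*

*Proof.* We may assume $N\ne0$. Write $Y=Y_t$, and let $B,B'$ be the two blocks of size $m$. Congruences are modulo $K+I_{t'}$.

Suppose that $g$ is multilinear in its slots and alternating in every block except possibly $B'$. Let $z$ be a slot of $g$ that lies in $B'$ or outside $Y$. Then $g-\sum_{b\in B}(b\,z)g$ is alternating in $B\cup\{z\}$ and in all blocks other than $B,B'$. Hence
$$g\equiv\sum_{b\in B}(b\,z)g.\tag{11}$$
The same holds with $B$ and $B'$ interchanged. Steps 1 and 2 derive from (11) the trace identities of Razmyslov and Zubrilin.

*Step 1: a finitely generated algebra of traces acts on $N$.*

Let $f\in eW(Y)$ and $u\in\mathcal A$. Apply (11) to $u_zf$ for each $z\in B'$. Then apply it to $f$ with the blocks interchanged. This gives
$$\sum_{z\in B'}u_zf\equiv\sum_{b\in B}u_b\sum_{z\in B'}(b\,z)f\equiv\sum_{b\in B}u_bf.$$
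So the two sums define the same operator $\tau(u)$ on $N$.

Let $\Gamma$ be the algebra of operators coming from $\Sigma$-invariant tensors in $\mathcal A^{\otimes Y}$. It acts on $N$, and it is generated by symmetric operators that each involve only one block. Since $\tau(u)$ can be computed in either of two blocks, it commutes with $\Gamma$. In particular, the $\tau(u)$ generate a commutative graded $G$-algebra $T$ of operators on $N$, with $T_0=F$.

Let $T_+$ be the part of $T$ of positive degree. Newton's identities for the $m$ operators $u_b$ show that $\tau(u^{m+1})\in T_+^2$ for $u\in\mathcal A_+$. By Lemma 4.2, $T$ is generated by the $\tau(u)$ with $u$ a word of length less than $\ell$.

*Step 2: long Lie elements can be shortened using $T$.*

Let $z\notin Y$ and $g\in eW(Y\cup\{z\})$. Applying (11) to $u_z^jg$ gives
$$u_z^jg\equiv\sum_{b\in B}u_b^j\,(b\,z)g\qquad(j\ge0).$$
Put $p(\xi)=\prod_{b\in B}(\xi-u_b)$. Apply the coefficient of $\xi^j$ in $p$ to the $j$-th congruence, and sum over $j$. We obtain
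$$p(u_z)g\equiv\sum_{b\in B}p(u_b)(b\,z)g=0.$$

For $w\in\mathfrak f$, let $\bar g(w)\in N$ be the class of the result of substituting $w$ for $z$. For $u\in\mathcal A_+$, the non-leading coefficients of $p$ act on $N$ as elements of $T_+$, again by Newton's identities. Thus $\bar g(u^m\cdot w)\in T_+\bar g(\mathfrak f)$.

By Lemma 4.2, $\bar g(\mathfrak f_n)\subseteq T_+\bar g(\mathfrak f)$ for $n>\ell$. For $g$ homogeneous in degree, induction on $n$ yields
$$\bar g(\mathfrak f)\subseteq T\,\bar g(E).\tag{12}$$

*Step 3: a Poincaré–Birkhoff–Witt filtration.*

Let $W^{(p)}$ be the span of the elements
$$(w_1)_{y_1}\cdots(w_q)_{y_q}f_0,\qquad q\le p,\quad w_i\in\mathfrak f,\quad y_i\in Y,\tag{13}$$
where $f_0$ lies in the finite-dimensional degree zero part of $W(Y)$. By the Jacobi identity, $W(Y)$ is spanned by brackets of elements $u\cdot y^\epsilon$, one for each $y\in Y$. So the spaces $W^{(p)}$ exhaust $W(Y)$. Define $W_E^{(p)}$ in the same way, with all $w_i\in E$.

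Let $N^{(p)}$ be the $T$-submodule of $N$ generated by the image of $eW^{(p)}$. We claim that it is already generated by the image of $eW_E^{(p)}$.

Take the $w_i$ homogeneous in degree, apply $e$ to (13), and regard the result as a function of one $w_i$. It has the form $g(w_i)$ with $g\in eW(Y\cup\{z\})$. To obtain $g$, use the substitution $y_i\mapsto[z,y_i]$ in place of $(w_i)_{y_i}$. So (12) lets us replace the $w_i$, one at a time, by elements of $E$, with coefficients in $T$. This proves the claim.

On $\operatorname{gr}W=\bigoplus_p W^{(p)}/W^{(p-1)}$, the operators $w_y$ with $w\in\mathfrak f$ commute at different slots. At the same slot they supercommute, because the supercommutator of $w_y$ and $w'_y$ is $\pm[w,w']_y$, which raises the filtration by only one. Hence the polynomial algebra
$$C=\operatorname{Sym}\bigl(E_{\mathrm{even}}^{\oplus Y}\bigr)$$
acts on $\operatorname{gr}W$.

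The images of the $W_E^{(p)}$ form a $C$-submodule $Q$ of $\operatorname{gr}W$. It is finitely generated, because a product containing the same odd basis element twice at the same slot acts as zero. By Noether's theorem, $C^\Sigma$ is finitely generated and $C$ is a finite module over it. Therefore $eQ$ is a finitely generated $C^\Sigma$-module.

By the claim, there is a surjective $T$-linear $G$-map
$$T\otimes eQ\longrightarrow\operatorname{gr}N=\bigoplus_pN^{(p)}/N^{(p-1)}.\tag{14}$$
An element of $C^\Sigma$ of polynomial degree $j$ lifts, by averaging over $\Sigma$, to an operator in $\Gamma$ that maps each $W^{(p)}$ into $W^{(p+j)}$. By Step 1 this operator commutes with $T$ on $N$. So it maps $N^{(p)}$ into $N^{(p+j)}$ and induces an operator on $\operatorname{gr}N$ compatible with (14).

It follows that the kernel of (14) is a submodule over $T\otimes C^\Sigma$. Thus $\operatorname{gr}N$ is a finitely generated equivariant module over the finitely generated commutative algebra $T\otimes C^\Sigma$. By complete reducibility, $N\cong\operatorname{gr}N$ as $G$-modules. ∎

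### 4.3. Proof of Theorem B

Start with the type $t_0$ consisting of $2^{c-1}$ entries equal to $1$. Repeatedly replace two smallest entries $m,m$ by $m+1$. This gives a sequence of types $t_0,t_1,\dots,t_s=(c)$. For $0\le j<s$, let $N^j$ be the module of finite type that Proposition 4.4 attaches to $t_j$ and $t_{j+1}$.

Let $\bar I_j$ be the image of $I_{t_j}\cap\mathfrak f$ in $\mathfrak q$. Then $\bar I_0$ contains $\mathfrak q_n$ for $n\ge2^{c-1}$, and $\bar I_s=0$ by Lemma 4.1. By Lemma 4.3 and the stability of $K$ and $I_{t_{j+1}}$, evaluation induces surjections of $G$-modules
$$N^j\otimes E^{\otimes Y_{t_j}}\longrightarrow\bar I_j/(\bar I_j\cap\bar I_{j+1}).$$
So, by complete reducibility, $\mathfrak q_n$ embeds for large $n$ in the $G$-module
$$\bigoplus_{j<s}N^j\otimes E^{\otimes Y_{t_j}}.\tag{15}$$
In particular, $\dim\mathfrak q_n$ is polynomially bounded.

Since $L$ is not nilpotent, every $\mathfrak q_n$ is nonzero. So some $N^j$ is infinite-dimensional. Let $\beta$ be the largest of the algebraic numbers that Proposition 2.2 assigns to the infinite-dimensional $N^j$.

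Tensoring with a fixed finite-dimensional module moves highest weights a bounded distance. Hence (15) gives $\|\mathfrak q\|_n\preccurlyeq\beta^n$, and (8) gives $c_n(L)\preccurlyeq\beta^n$.

Conversely, choose $j$ for which $\beta$ is attained. Proposition 2.2, (9) and Lemma 2.1 give
$$\beta^n\preccurlyeq\max_{0\le i\le k}\|N^j\|_{n+i}\preccurlyeq\max_{0\le i\le k}c_{n+i}(L)\preccurlyeq c_n(L).$$
This proves Theorem B. ∎

## 5. The role of the hypotheses

The two theorems have no common extension to all almost nilpotent algebras. The following example is in the spirit of [18].

Take a basis consisting of $a,b,c$ and elements $z_{N,i}$, where $N$ runs over the factorials and $0\le i\le3N$. Put $z_{N,i-1}s=z_{N,i}$ if $s$ is the $i$-th letter of the word $a^Nb^Nc^N$. Let all other products of basis elements be zero. This algebra has a square-zero ideal of codimension $3$, so it satisfies a Capelli identity.

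Only left-normed monomials can be nonzero. Let $v$ run over the subwords of $n$ consecutive letters of the words $a^Nb^Nc^N$. There are at most $(n+1)^2$ of them. If $r(v)$ is the number of rearrangements of $v$, evaluation on basis elements gives
$$\max_vr(v)\le c_{n+1}\le(n+1)\sum_vr(v).$$

For $n=3\cdot k!$, the left side is $3^n$ up to a polynomial factor. For $n=3\cdot k!+1$ with $k\ge3$, every $v$ involves at most two distinct letters, so $r(v)\le2^n$. Hence the exponent does not exist. Thus Theorem A needs finite dimension, and Theorem B needs the Lie identities.

We do not settle the existence of the exponent for Lie algebras of exponential growth whose cocharacter lies in no hook.

## References

1. S. A. Amitsur, A. Regev, *PI-algebras and their cocharacters*, J. Algebra 78 (1982), 248–254.
2. A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987), 118–175.
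3. A. Giambruno, S. Mishchenko, M. Zaicev, *Codimensions of algebras and growth functions*, Adv. Math. 217 (2008), 1027–1052.
4. A. Giambruno, I. Shestakov, M. Zaicev, *Finite-dimensional non-associative algebras and codimension growth*, Adv. Appl. Math. 47 (2011), 125–139.
5. A. Giambruno, M. Zaicev, *On codimension growth of finitely generated associative algebras*, Adv. Math. 140 (1998), 145–155; *Exponential codimension growth of PI algebras: an exact estimate*, Adv. Math. 142 (1999), 221–243.
6. A. Giambruno, M. Zaicev, *Proper identities, Lie identities and exponential codimension growth*, J. Algebra 320 (2008), 1933–1962.
7. A. Giambruno, M. Zaicev, *On codimension growth of finite-dimensional Lie superalgebras*, J. London Math. Soc. 85 (2012), 534–548.
8. A. S. Gordienko, *On H-simple not necessarily associative algebras*, arXiv:1508.03764.
9. F. D. Grosshans, *Algebraic Homogeneous Spaces and Invariant Theory*, Lecture Notes in Math. 1673, Springer, 1997.
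10. A. Kanel-Belov, Y. Karasik, L. H. Rowen, *Computational Aspects of Polynomial Identities, Vol. I: Kemer's Theorems*, 2nd ed., CRC Press, 2016.
11. S. P. Mishchenko, V. M. Petrogradsky, *Exponents of varieties of Lie algebras with a nilpotent commutator subalgebra*, Comm. Algebra 27 (1999), 2223–2230.
12. C. Procesi, *The invariant theory of n×n matrices*, Adv. Math. 19 (1976), 306–381.
13. Yu. P. Razmyslov, *Identities of Algebras and Their Representations*, Transl. Math. Monogr. 138, AMS, 1994.
14. D. Repovš, M. Zaicev, *On the codimension growth of almost nilpotent Lie algebras*, arXiv:1602.02940.
15. D. Repovš, M. Zaicev, *Graded PI-exponents of simple Lie superalgebras*, arXiv:1603.06192.
16. D. Repovš, M. Zaicev, *On existence of PI-exponents of unital algebras*, arXiv:2006.10335.
17. M. Zaicev, *Integrality of exponents of codimension growth of finite-dimensional Lie algebras*, Izv. Math. 66 (2002), 463–487.
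18. M. Zaicev, *On existence of PI-exponents of codimension growth*, Electron. Res. Announc. Math. Sci. 21 (2014), 113–119.
19. M. Zaicev, S. Mishchenko, *An example of a variety of Lie algebras with a fractional exponent*, J. Math. Sci. 93 (1999), 977–982.
20. M. Zaicev, D. Repovš, *A four-dimensional simple algebra with fractional PI-exponent*, arXiv:1310.5471.
21. M. Zaicev, D. Repovš, *Codimensions of identities of solvable Lie superalgebras*, arXiv:2407.17122.
22. K. A. Zubrilin, *Algebras satisfying Capelli identities*, Sb. Math. 186 (1995), 359–370.
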